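\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage{enumitem}
\usepackage[breakable]{tcolorbox}
\usepackage[hidelinks]{hyperref}
\setlist{topsep=4pt,itemsep=3pt,parsep=0pt}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathscr C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbf A}
\newcommand{\Oh}{\mathcal O}
\newcommand{\Os}{\mathcal O^*}
\newcommand{\eps}{\varepsilon}
\newcommand{\by}{{\bar y}}
\newcommand{\bz}{{\bar z}}
\newcommand{\bd}{{\bar d}}
\newcommand{\inAppendix}{$\clubsuit$}
\DeclareMathOperator{\grid}{grid}
\DeclareMathOperator{\Rest}{Rest}
\DeclareMathOperator{\bx}{box}
\DeclareMathOperator{\Clique}{Clique}
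\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newtcolorbox{algobox}{breakable,colback=black!5,colframe=black!40,boxrule=0.5pt}

\title{Sparse Dictionaries and a Sum-Product Dichotomy:\\ Monadic Dependence over Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Monadic dependence was recently shown to be the exact limit of tractable first-order model checking on hereditary graph classes. We determine the corresponding limit for matrices and tensors over an arbitrary infinite field, where the basic problem is to evaluate \emph{sum-product expressions}, that is, weighted homomorphism counts. Call a class of matrices \emph{dependent} if no fixed expression with vertex weights produces all 0/1 matrices from it. For adjacency matrices this is monadic dependence, but the notion also covers Cauchy matrices, which have no large blocks of low rank.

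We prove two results. First, dependent classes are exactly those with \emph{sparse dictionaries}: each of the $t^k$ vectors defined by an expression with $k$ parameters from a $t$-element set is a linear combination of $\Oh(1)$ vectors from one list of length $\Oh(t^{1+\eps})$. Second, on a dependent class every expression is computed, as a polynomial in the vertex weights, by an arithmetic circuit of size $\Oh(n^{2+\eps})$. A randomized fixed-parameter algorithm finds this circuit from the matrix alone. Every other hereditary class expresses the clique polynomials. Under the standard hardness assumption for these polynomials, this classifies all hereditary classes of matrices, and of tensors of any fixed arity.
\end{abstract}

\section{Introduction}\label{sec:intro}

In the \emph{sum-product problem}, we are given a matrix $A\colon V\times V\to\F$ over a field $\F$, a directed graph $H$ on $[k]=\{1,\ldots,k\}$, and weights $w_1,\ldots,w_k\colon V\to\F$. We have to compute
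\begin{equation}\label{eq:sp}
 P_H^A(w)\coloneqq\sum_{z_1,\ldots,z_k\in V}\ \prod_{ij\in E(H)}A(z_i,z_j)\prod_{i=1}^k w_i(z_i).
\end{equation}
More generally, $A$ may be a \emph{structure} $\A$ consisting of several tensors on $V$, and $H$ a \emph{network} that applies these tensors to tuples of variables. Counting homomorphisms and subgraphs, evaluating partition functions, and answering aggregate queries all come down to such sums. Brute force takes about $n^k$ steps, where $n=|V|$. The problem is \emph{fixed-parameter tractable} on a class of structures if $f(H)\cdot n^c$ steps suffice, for a constant $c$ independent of $H$.

Complete classifications are known when only $H$ is restricted~\cite{DJ}, and when $\A$ is fixed and $H$ is large~\cite{CC}. We consider the regime of algorithmic meta-theorems, in which $H$ is small but arbitrary and $\A$ comes from a restricted class. Here, counting homomorphisms is tractable on nowhere dense graph classes~\cite{sparsity}, and Bressan, Goldberg, Meeks, and Roth~\cite{BGMR} proved hardness results on all other subgraph-closed classes. Toru\'nczyk~\cite{aggregate} showed that on classes of bounded expansion, weighted queries compile into circuits of linear size.

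For first-order model checking, the theory now extends far beyond the nowhere dense case~\cite{GKS}. A graph class is \emph{monadically dependent}~\cite{BS} if no first-order formula produces all graphs from its colored members. Dreier, M\"ahlmann, McCarty, Pilipczuk, and Toru\'nczyk~\cite{source} proved that such classes have almost linear neighborhood complexity and almost bounded radius-1 merge-width. The latter bound was extended to all radii in~\cite{abmw}. Dreier, M\"ahlmann, and Toru\'nczyk~\cite{mc} then showed that model checking is fixed-parameter tractable on these classes, matching their hardness result for all other hereditary graph classes~\cite{flip}.

This theory rests on finitely many types and on homogeneous blocks, and neither is available for matrices. For example, the \emph{Cauchy matrix} of distinct points $p_x\in\F$ has off-diagonal entries $1/(p_x-p_y)$. All its square submatrices with disjoint row and column sets are nonsingular, so it cannot be broken up by flips, or even by perturbations of low rank. Nevertheless, sum-product is tractable on Cauchy matrices. It becomes hard when the entries above the diagonal are replaced by zeros.

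We show that a single condition accounts for all tractable cases. Throughout, $\F$ is a fixed infinite field.\footnote{Structures over a finite field can be treated in an infinite extension. Algorithms perform field operations and zero tests at unit cost, and may draw a random element from a subset of $\F$ of prescribed finite size.} A \emph{term} is a finite sum of expressions like \eqref{eq:sp} in which some variables are left free; see Section~\ref{sec:dict} for details. Terms play the role of formulas, and weights play the role of colors.

\begin{definition}\label{def:dep}
A class $\CC$ of structures is \emph{monadically dependent over $\F$}, or just \emph{dependent}, if for every term $B(a,b)$ there is a 0/1 matrix that is not a submatrix of $B$ for any structure in $\CC$ and any weights.
\end{definition}

Our contributions are as follows.
\begin{description}
\item[Result I:] Dependent classes are characterized by having \emph{sparse dictionaries}, a strong linear-algebraic form of almost linear neighborhood complexity.
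\item[Result II:] Using dictionaries, we solve the sum-product problem in randomized fixed-parameter time on every dependent class. On every other hereditary class, it is as hard as the clique polynomial.
\end{description}
The next proposition shows the scope of the definition. (Proofs of statements marked with \inAppendix{} are deferred to the appendix.) A matrix with linearly ordered index set is \emph{$d$-quasiseparable} if every block strictly above or strictly below the diagonal has rank at most $d$. It is \emph{$d$-Cauchy-like} if its off-diagonal entries have the form $\sum_{i=1}^d f_i(x)g_i(y)/(p_x-p_y)$, with distinct points $p_x$. This includes Loewner matrices and Christoffel--Darboux kernels.

\begin{proposition}[\inAppendix]\label{prop:examples}
\leavevmode
\begin{enumerate}[label=(\alph*)]
\item The adjacency matrices of a graph class form a dependent class if and only if the graph class is monadically dependent.
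\item The following classes are dependent: matrices with arbitrary entries whose supports form a nowhere dense graph class, $d$-quasiseparable matrices, and $d$-Cauchy-like matrices, for fixed $d$.
\item The lower triangular parts of Cauchy matrices do not form a dependent class, and neither do the Fourier matrices over $\mathbb C$.
\end{enumerate}
\end{proposition}

\paragraph{Sparse dictionaries\!\!} take the place of bounds on the number of types. A term $F(x;y_1,\ldots,y_k)$ assigns to each tuple $\by$ the vector $F(\cdot\,;\by)\in\F^V$. A typical example is the entrywise product of $k$ columns. These vectors may all be different. We prove that they nevertheless satisfy very many short linear relations.

\begin{theorem}\label{thm:dict}
A class $\CC$ is dependent if and only if for every term $F(x;y_1,\ldots,y_k)$ and every $\eps>0$ there is a constant $c$ with the following property. For every $\A\in\CC$, all weights, and every $Y\subseteq V$, there is a set $D\subseteq Y^k$ with
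\[|D|\le c\,|Y|^{1+\eps}\]
such that every vector $F(\cdot\,;\by)$ with $\by\in Y^k$ is a linear combination of at most $c$ vectors $F(\cdot\,;\bd)$ with $\bd\in D$.
\end{theorem}

In particular, these vectors span a space of dimension $|Y|^{1+o(1)}$. For products of columns of an adjacency matrix, this consequence alone yields the neighborhood complexity theorem of~\cite{source}. From that paper and from~\cite{stable} we take the strategy of finding a definable sparse structure inside a dense one. In~\cite{source} it is extracted from Hamming graphs, by induction on the VC-dimension. In our proof it consists of the tuples whose vector lies in no short relation. Any few such tuples can be selected by a linear functional, and a linear functional is just a weight function.

\paragraph{Arithmetic circuits\!\!} are the output of our algorithm. For fixed $\A$ and $H$, we view $P_H^\A$ as a polynomial in the $kn$ weights. Circuits use binary additions and multiplications, and constants from $\F$.

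\begin{theorem}\label{thm:algo}
There is a randomized algorithm that takes an $n$-element structure $\A$ of arity at most $r$, a network $H$, and a rational $\eps>0$, and has the following guarantee. If $\A$ belongs to a dependent class $\CC$, then with probability at least $2/3$ the algorithm stops after $\Oh_{\CC,H,\eps}(n^{r+8})$ steps and returns a circuit of size $\Oh_{\CC,H,\eps}(n^{2+\eps})$ that computes $P_H^\A$.
\end{theorem}

So after preprocessing, each choice of weights is handled in almost quadratic time, regardless of the treewidth of $H$ and of the arity. The algorithm is told nothing about the class and needs no decomposition. It treats planar graphs, graphs of bounded twin-width, and Cauchy matrices in the same way.

For the converse, consider the \emph{clique polynomials}
\[\Clique_{m,k}\coloneqq\sum_{S\subseteq[m],\,|S|=k}\ \prod_{i,j\in S,\,i<j}E_{ij}\prod_{i\in S}X_i .\]
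Bl\"aser and Engels~\cite{BE} introduced the algebraic counterparts VFPT and VW[1] of FPT and W[1], and proved that this family is VW[1]-complete. The standard hardness assumption is $\Clique\notin\mathrm{VFPT}$. It says that there is no constant $c$ for which these polynomials have circuits of size $\Oh_k(m^c)$ over $\F$.

\begin{theorem}\label{thm:dichotomy}
Assume $\Clique\notin\mathrm{VFPT}$. The following are equivalent for every hereditary class $\CC$ of structures.
\begin{enumerate}[label=(\arabic*)]
\item $\CC$ is dependent.
\item The sum-product problem on $\CC$ has a randomized fixed-parameter algorithm.
\item For some $c$, the polynomials $P_H^\A$ with $\A\in\CC$ have circuits of size $\Oh_H(n^c)$.
\item For every $\eps>0$, they have circuits of size $\Oh_{H,\eps}(n^{2+\eps})$.
\end{enumerate}
\end{theorem}

The assumption is used only for (3)$\Rightarrow$(1). Terms can count but cannot test for zero, so Theorem~\ref{thm:algo} neither uses nor subsumes the model checking theorem of~\cite{mc}. We made no attempt to lower the exponent $r+8$. A more interesting question, which we leave open, is whether circuits of size $n^{1+\eps}$ always exist. A positive answer would have to include a fast multiplication algorithm for Cauchy matrices.

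\section{Sparse Dictionaries}\label{sec:dict}

In this section we prove Theorem~\ref{thm:dict}, in an algorithmic form needed later. We first fix the terminology.

\paragraph{Structures and terms}
A \emph{structure} $\A$ consists of a finite set $V$ and, for every symbol $R$ of a fixed finite signature, a tensor $R\colon V^{\mathrm{ar}(R)}\to\F$. A class is \emph{hereditary} if it is closed under restricting all tensors to a subset of $V$.

A \emph{network} $H$ consists of variables $z_1,\ldots,z_k$ and a list of \emph{constraints} $R(z_{i_1},\ldots,z_{i_{\mathrm{ar}(R)}})$. Both variables and constraints may be repeated. Given a weight function $w_i\colon V\to\F$ for each variable, we multiply all constraints and all factors $w_i(z_i)$. Summing this product over all variables gives $P_H^\A(w)$. If some variables are declared \emph{free} and are not summed over, we get a function of those variables. A \emph{term} is a finite sum of networks with the same free variables, each network having its own weights.

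By distributivity, terms are closed under sums, products, and summing out a variable against a weight function. In each case, the new term depends only on the old terms, and not on their weights or on the structure.

\paragraph{Grids}
An \emph{$m$-grid} for a term $F(x;a,b)$ in $\A$ consists of weights and elements $a_1,\ldots,a_m$, $b_1,\ldots,b_m$ such that the $m^2$ vectors $F(\cdot\,;a_i,b_j)\in\F^V$ are linearly independent. The \emph{grid number} $\grid_F(\A)$ is the largest $m\ge0$ for which there is an $m$-grid.

Let $J_m$ be the $m^2\times 2m$ edge-vertex incidence matrix of $K_{m,m}$. For a term $B(a,b)$, put $\widehat B(x;a,b)\coloneqq B(x,a)B(x,b)$.

\begin{lemma}\label{lem:grid}
Let $F(x;a,b)$ be a term.
\begin{enumerate}[label=(\roman*)]
\item The number $\grid_F(\A)$ does not change if weights may be taken from an extension field of $\F$. If it is at least $m$, then some restriction of $\A$ to $\Oh_F(m^2)$ elements has an $m$-grid.
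\item There is a term $B_F(a,a')$ such that for every $m$-grid for $F$ and every $E\in\F^{m\times m}$, suitable weights give $B_F(a_i,a_j)=E_{ij}$ for all $i,j$. The weights of $a,a'$ do not depend on $E$, and all other weights are affine functions of $E$.
\item If $J_m$ is a submatrix of a term $B$ in $\A$ for some weights, then $\grid_{\widehat B}(\A)\ge m$.
\end{enumerate}
Consequently, a class is dependent if and only if each grid number is bounded on it.
\end{lemma}
\begin{proof}
(i) A grid is witnessed by a nonzero minor of order $m^2$. Regard this minor as a polynomial in the weights. It has coefficients in $\F$ and degree $\Oh_F(m^2)$. Since it is a nonzero polynomial and $\F$ is infinite, it takes a nonzero value over $\F$.

Now choose one of its monomials. Let $U$ consist of the elements $a_i,b_j$, the $m^2$ values of $x$ used by the minor, and the elements whose weights occur in the monomial. Setting all weights outside $U$ to zero leaves a nonzero polynomial. This polynomial is the same minor in the restriction of $\A$ to $U$.

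(ii) By linear independence, there is $\lambda_E\in\F^V$, depending linearly on $E$, such that $G_E(a,b)\coloneqq\sum_x\lambda_E(x)F(x;a,b)$ satisfies $G_E(a_i,b_j)=E_{ij}$. Writing $I$ for the identity matrix, take
\[B_F(a,a')\coloneqq\sum_{b\in\{b_1,\ldots,b_m\}}G_E(a,b)\,G_I(a',b).\]
The range of $b$ is enforced by a 0/1 weight.

(iii) The entrywise products of two columns of $J_m$, one from each side of $K_{m,m}$, are the $m^2$ unit vectors.
\end{proof}

Our bounds hold for every structure, with a polynomial dependence on its grid numbers. We write $\Os(\cdot)$ to hide a factor $c(1+g)^c$, where $g$ is the maximum of $\grid_{F'}(\A)$ over a finite set of terms $F'$. Both $c$ and this set depend only on the term or network under consideration and on the parameter $\delta$ or $\eps$. On a dependent class, the hidden factor is a constant.

\paragraph{Finding short relations}
We need one fact about graphs. It is an algorithmic version of a theorem of Dvo\v r\'ak~\cite{dvorak} and Jiang~\cite{jiang}.

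\begin{lemma}[\inAppendix]\label{lem:subdiv}
For every rational $\delta\in(0,1)$ one can compute numbers $\rho,t_0$ and $\gamma>0$ such that the following holds for all $t\ge t_0$. Given a graph with at most $t$ vertices and minimum degree at least $t^\delta$, one can find in time $\Oh_\delta(t^3)$ a subdivision of a clique of order at least $t^\gamma$ in which each edge is replaced by a path of length at most $\rho$.
\end{lemma}

For the next two lemmas, fix a term $F(x;y_1,\ldots,y_k)$, an $n$-element structure, weights, and a nonempty set $Y\subseteq V$. Put $t\coloneqq2|Y|$ and $v_\by\coloneqq F(\cdot\,;\by)$. We say that a set $R$ of tuples \emph{spans} $\by$ if $v_\by$ lies in the span of $\{v_\bz:\bz\in R\}$. A \emph{box} is a set $X_1\times\cdots\times X_k\subseteq Y^k$, and $\bx(Q)$ is the smallest box containing $Q$. The procedures below access the structure only by querying vectors $v_\bz$.

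\begin{lemma}\label{lem:thin}
Let $\delta\in(0,1)$ be rational. There is a deterministic procedure that, given $Q\subseteq Y^k$, computes
\begin{itemize}
\item a set $\Rest(Q)\subseteq Q$ of size $\Os(t^{1+k\delta})$, and
\item for every $\by\in Q\setminus\Rest(Q)$, a set $R(\by)\subseteq\bx(Q)\setminus\{\by\}$ of size $\Os(1)$ that spans $\by$.
\end{itemize}
It has at most $|Q|+1$ rounds, each with $\Os(1)$ queries and $\Os(|Q|+n^3)$ other steps.
\end{lemma}
\begin{proof}
Take $k$ disjoint copies of $Y$, called \emph{sides}. For $i\ne j$, the \emph{shadow} $\Gamma_{ij}$ of $Q$ is the bipartite graph between sides $i$ and $j$ with the edges $y_iy_j$ for $\by\in Q$. It has $t$ vertices. Let $\rho,t_0,\gamma$ be as in Lemma~\ref{lem:subdiv}. All choices below are made according to a fixed order on $V$.

\begin{algobox}
\textbf{The procedure.} Repeat the following. When it stops, return the current set $Q$ as the rest.
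\begin{enumerate}[leftmargin=*]
\item Stop if $t<t_0$, or if no shadow has a subgraph of minimum degree at least $t^\delta$.
\item Apply Lemma~\ref{lem:subdiv} to such a subgraph of some $\Gamma_{ij}$, obtaining a subdivided clique of order $M\ge t^\gamma$. For each edge $e$ of the subdivision, choose a tuple $\by_e\in Q$ that gives rise to $e$.
\item For $\mu=2,\ldots,M$, let $Q_\mu$ consist of the tuples $\by_e$ for the edges $e$ on the paths between the first $\mu$ branch vertices. Test whether some $\by\in Q_\mu$ is spanned by $\bx(Q_\mu)\setminus\{\by\}$. At the first success, record this set as $R(\by)$, delete $\by$ from $Q$, and begin a new round. Stop if all tests fail.
\end{enumerate}
\end{algobox}

\begin{claim}\label{clm:success}
There is $\mu_0=\Os(1)$ such that the test never fails for $\mu=\mu_0$.
\end{claim}
\begin{proof}
Suppose the test fails for $\mu$, and write $\bx(Q_\mu)=X_1\times\cdots\times X_k$. Then for every $\by_e\in Q_\mu$ there is $\lambda_e\in\F^V$ such that, for $\bz\in\bx(Q_\mu)$, the sum $\sum_x\lambda_e(x)v_\bz(x)$ is $1$ if $\bz=\by_e$ and $0$ otherwise. Consider the term
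\[G(z_i,z_j)\coloneqq\sum_{x}\ \sum_{(z_l)_{l\ne i,j}}\lambda(x)\,F(x;\bz)\prod_{l=1}^k\mathbf 1_{X_l}(z_l).\]
For $\lambda=\lambda_e$, the matrix $G$ has entry $1$ at $e$ and is zero elsewhere. By adding up such functionals, we can make $G$ the indicator matrix of any set of edges of the subdivided $K_\mu$. Now consider the term
\[B_{ij}\coloneqq\sum_{\substack{2\le\ell\le\rho\\ \ell\text{ even}}}G_{\ell,1}\,G_{\ell,2}^{\mathsf T}\cdots G_{\ell,\ell-1}\,G_{\ell,\ell}^{\mathsf T},\]
where the products are matrix products and each $G_{\ell,h}$ is a copy of $G$ with its own weights. This term depends only on $F,i,j,\rho$.

At least $\mu/2$ of the branch vertices lie on the same side, say side $i$. The paths between them have even length. Let $m$ satisfy $m^2+2m\le\mu/2$, and identify the rows and the columns of $J_m$ with distinct branch vertices on side $i$. For each entry $1$ of $J_m$, select the corresponding path, directed from its row to its column. Let $G_{\ell,h}$ indicate the $h$th edges of the selected paths of length $\ell$. The paths are internally disjoint, so $B_{ij}$ equals $J_m$ on these rows and columns. By Lemma~\ref{lem:grid}(iii), $\grid_{\widehat B_{ij}}(\A)\ge m$.

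Hence we may take $\mu_0\coloneqq2(m^2+2m)$ for $m\coloneqq1+\max_{i\ne j}\grid_{\widehat B_{ij}}(\A)$.
\end{proof}

By the claim, only values $\mu\le\mu_0$ are ever tested. Thus every box considered has at most $(\rho\mu_0^2)^k=\Os(1)$ tuples. This bounds both $|R(\by)|$ and the cost of a round.

It remains to bound the final set $Q$. If the procedure stops because $t<t_0$ or because all tests fail, then $t\le\max(t_0,\mu_0^{1/\gamma})$, so $|Q|\le t^k=\Os(1)$. Otherwise, every subgraph of every shadow has at most $t^\delta$ times as many edges as vertices. The union of the shadows is then $2kt^\delta$-degenerate and has at most $kt$ vertices. So it has at most $kt(2kt^\delta)^{k-1}$ cliques of order $k$, and distinct tuples of $Q$ give distinct cliques.
\end{proof}

\paragraph{From relations to dictionaries}
The relations of Lemma~\ref{lem:thin} may be circular, so they do not yet give a dictionary. We now make them point into a much smaller box. The tool is a sampling argument in the spirit of Clarkson~\cite{clarkson}: a random box to which the coordinates of $\by$ are added looks like a random box that happens to contain $\by$.

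\begin{lemma}\label{lem:dict}
Let $\eps\in(0,1)$ be rational. There is a randomized procedure that, given $Q\subseteq Y^k$ with $|Q|\le N$, computes a set $D\subseteq Y^k$ of expected size $\Os(|Y|^{1+\eps})$ and, for every $\by\in Q$, a set $S(\by)\subseteq D$ of size $\Os(1)$ that spans $\by$. For $N\ge1$ it uses $\Os(N^2)$ queries and $\Os(N^2(N+n^3))$ other steps.
\end{lemma}
\begin{proof}
Let $\delta\coloneqq\eps/(2k)$ and $L\coloneqq\lceil k/\delta\rceil$, and let $p$ be a power of $1/2$ with $t^{-\delta}/2\le p\le t^{-\delta}$. Let $s=\Os(1)$ bound the sizes of the sets $R(\by)$ in Lemma~\ref{lem:thin}.

We use a recursion of depth $L$. A call receives a box $X=X_1\times\cdots\times X_k$ and a set $Q'\subseteq X$. The first call receives $Y^k$ and $Q$. A call at depth $L$ adds all of $Q'$ to $D$. Every other call does the following.
\begin{enumerate}
\item For each $i$, choose $X_i'\subseteq X_i$ by keeping each element with probability $p$, all choices being independent. Write $X'\coloneqq\prod_iX_i'$ and $X'[\by]\coloneqq\prod_i(X_i'\cup\{y_i\})$.
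\item For each $\by\in Q'$, apply Lemma~\ref{lem:thin} to $Q'\cap X'[\by]$. If $\by\in\Rest(Q'\cap X'[\by])$, call $\by$ \emph{stuck} and add it to $D$.
\item If $\by$ is not stuck, it is spanned by a set $R(\by)\subseteq X'[\by]\setminus\{\by\}$. Each $\bz\in R(\by)$ differs from $\by$ in some coordinate $i$, and then $z_i\in X_i'$. Add $\bz$ to a set $Q'_i$ for one such $i$.
\item For each $i$, recurse on $Q'_i$ and the box obtained from $X$ by replacing $X_i$ with $X_i'$.
\end{enumerate}
By induction from the leaves, every tuple of $Q$ is spanned by at most $s^L=\Os(1)$ tuples of $D$, and we obtain them by following the recorded sets. The number of calls depends only on $k$ and $\eps$, and each call receives at most $s^LN$ tuples. This gives the stated cost.

We now bound the size of $D$. Consider a call at depth less than $L$, and condition on its input. For $\by\in Q'$, the box $X'[\by]$ has the same distribution as $X'$ conditioned on the event $\by\in X'$, which has probability $p^k$. Since $\Rest$ is a deterministic function of its argument and $\Rest(Q'\cap X')\subseteq X'$, we get
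\[\Pr[\by\text{ is stuck}]=\Pr[\by\in\Rest(Q'\cap X')\mid\by\in X']=p^{-k}\Pr[\by\in\Rest(Q'\cap X')].\]
Summing over $\by\in Q'$, the expected number of stuck tuples is
\[p^{-k}\cdot\mathbb E\,|\Rest(Q'\cap X')|\le\Os(t^{1+2k\delta})=\Os(|Y|^{1+\eps}).\]
Finally, the box of a call at depth $L$ has expected size $|Y|^kp^L\le1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dict}]
If $\CC$ is dependent, apply Lemma~\ref{lem:dict} to $Q=Y^k$ and take an outcome in which $|D|$ is at most its expectation. Conversely, suppose dictionaries exist. Given an $m$-grid, take $Y=\{a_1,\ldots,a_m,b_1,\ldots,b_m\}$ and $\eps=1/2$. Then $m^2\le c(2m)^{3/2}$, so all grid numbers are bounded.
\end{proof}

\paragraph{Neighborhood complexity}
Let us see how the bound of~\cite{source} follows. Let $A$ be the adjacency matrix of a graph from a monadically dependent class, and let $d\ge1$ bound the VC-dimension in this class. The functions of $x$ that depend only on $N(x)\cap Y$ form a vector space. Its dimension is the number of distinct neighborhoods in $Y$, and it is spanned by the products $\prod_{y\in S}A(x,y)$ for $S\subseteq Y$. As in~\cite{smolensky}, sets of size at most $d$ suffice: a set of size $d+1$ misses some trace, and this expresses its product through shorter ones. By Proposition~\ref{prop:examples}(a) and Theorem~\ref{thm:dict} for $F=\prod_{i=1}^dA(x,y_i)$, the dimension is at most $1+\Oh(|Y|^{1+\eps})$.

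\section{Arithmetic Circuits}\label{sec:circuits}

This section contains the proofs of Theorems~\ref{thm:algo} and~\ref{thm:dichotomy}.

\paragraph{Divisions}
It is convenient to allow divisions at first, and to remove them by Strassen's method~\cite{strassen}.

\begin{lemma}[\cite{strassen}]\label{lem:strassen}
Suppose a circuit with divisions computes a polynomial $P(w)$ of degree at most $k$, and we are given a point $w^0$ at which it does not divide by zero. Then in time $\Oh_k(1)$ per gate, we can convert it to a circuit for $P$ without divisions.
\end{lemma}
\begin{proof}
Substitute $w^0+\tau(w-w^0)$ for $w$, and compute with power series in $\tau$ modulo $\tau^{k+1}$. The constant term of each divisor is a known nonzero element of $\F$, so its inverse can be expanded without divisions. The $k+1$ coefficients of the output sum to $P(w)$.
\end{proof}

\paragraph{Finding circuits}
We eliminate the variables of $H$ one at a time. Summing out a variable means applying a linear functional to a vector. We do this in full only for the vectors in a dictionary. Any other vector is a short combination of these, and the coefficients can be recovered from a few of its entries.

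To find the dictionaries, we must already be able to evaluate $P_H^\A$. For this we use a circuit for the network with one constraint fewer. The old circuit is only consulted and does not become part of the new one, so the exponent does not grow. A similar combination of learning and self-reduction appears in~\cite{IW}.

\begin{proof}[Proof of Theorem~\ref{thm:algo}]
We may assume $\eps\le1/4$. We prove the bounds for every structure, with $\Os$ in place of $\Oh$. Let $H$ have $k$ variables and $q$ constraints. Suppose for now that we have an oracle that evaluates $P_H^\A$.

Let $T_k(\bz)\in\F$ be the product of the constraints of $H$ at $\bz$. For $j<k$ and $\by\in V^j$, define
\begin{equation}\label{eq:sum}
T_j(\by)\coloneqq\sum_{x\in V}w_{j+1}(x)\,T_{j+1}(\by,x).
\end{equation}
These are polynomials in the weights, and $T_0=P_H^\A$. Each $T_j$ is given by a term, namely $H$ with its first $j$ variables free and of weight $1$. Also,
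\[T_j(\by)=P_H^\A(\mathbf 1_{\{y_1\}},\ldots,\mathbf 1_{\{y_j\}},w_{j+1},\ldots,w_k).\]
So for given weights, the vector $v_\by\coloneqq T_{j+1}(\by,\cdot)$ can be obtained with $n$ oracle calls.

\begin{algobox}
\textbf{The algorithm.} Draw all coordinates of a weight vector $w^0$ independently from a large finite set $\Omega\subseteq\F$. Put $Q_1\coloneqq V$. For $j=1,\ldots,k-1$, do the following with the weights $w^0$.
\begin{enumerate}[leftmargin=*]
\item Apply Lemma~\ref{lem:dict} to the term $T_{j+1}(\by,x)$, the set $Y=V$, and $Q_j\subseteq V^j$. This gives a set $D_j$, and sets $S(\by)\subseteq D_j$ for $\by\in Q_j$.
\item For each $\by\in Q_j$, discard tuples from $S(\by)$ until their vectors are independent, keeping the same span. Choose $X(\by)\subseteq V$ such that the matrix
\[M_\by\coloneqq\big(T_{j+1}(\bd,x)\big)_{\bd\in S(\by),\,x\in X(\by)}\]
is square and invertible.
\item Put $Q_{j+1}\coloneqq(D_j\times V)\cup\{(\by,x):\by\in Q_j,\ x\in X(\by)\}$.
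\end{enumerate}
Now build a circuit with inputs $w$ that has a gate for $T_j(\by)$ for all $j$ and all $\by\in Q_j$. For $j=k$, these gates are constants. For $j=k-1,\ldots,1$, first compute $T_j(\bd)$ for all $\bd\in D_j$ by~\eqref{eq:sum}. Then, for $\by\in Q_j$, compute
\begin{equation}\label{eq:interp}
T_j(\by)=\big(T_{j+1}(\by,x)\big)_{x\in X(\by)}\cdot M_\by^{-1}\cdot\big(T_j(\bd)\big)_{\bd\in S(\by)}^{\mathsf T},
\end{equation}
where the right side is $0$ if $S(\by)=\emptyset$. Invert $M_\by$ by Gaussian elimination, with pivots that are nonzero at $w^0$. Finally, compute $T_0$ by~\eqref{eq:sum} and apply Lemma~\ref{lem:strassen}.
\end{algobox}

By the definition of $Q_{j+1}$, every value of $T_{j+1}$ used on level $j$ has a gate. The sets were chosen for the weights $w^0$ only, so we must check that they work for indeterminate weights.

\begin{claim}\label{clm:generic}
For a suitable size of $\Omega$, the circuit computes $P_H^\A$ with probability at least $1-\frac1{10(q+1)}$.
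\end{claim}
\begin{proof}
Fix all random choices other than $w^0$, and imagine running steps 1--3 over the field $\F(w)$ with indeterminate weights. Call this the \emph{generic run}. All decisions that involve field elements are rank computations. We implement them by extending a nonsingular submatrix by one row and one column at a time. Thus each test asks whether a minor of a matrix with rows $v_\bz$ vanishes, and such a minor is a polynomial in $w$ of degree at most $kn$. Every set of tuples that occurs has at most $n^k$ elements. Hence the number of tests is at most a number $\Lambda=\Oh_{k,\eps}(n^{\Oh(k)})$ that is computable from $n,k,\eps$.

Choose $|\Omega|\ge10(q+1)kn\Lambda$. By the Schwartz--Zippel lemma~\cite{schwartz,zippel}, with the stated probability none of the nonzero minors tested in the generic run vanishes at $w^0$. Then the actual run and the generic run produce the same sets.

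In this case, for $\by\in Q_j$ we have $v_\by=\sum_{\bd\in S(\by)}c_\bd v_\bd$ with $c_\bd\in\F(w)$. Restricting to the coordinates in $X(\by)$ shows that the row vector $(c_\bd)$ is the product of the first two factors in \eqref{eq:interp}. Summing against $w_{j+1}$ gives $T_j(\by)=\sum_\bd c_\bd T_j(\bd)$. So \eqref{eq:interp} is an identity of rational functions. No divisor vanishes at $w^0$, so Lemma~\ref{lem:strassen} applies.
\end{proof}

\begin{claim}\label{clm:cost}
With probability at least $1-\frac1{10(q+1)}$, the circuit has size $\Os(n^{2+\eps})$, and the algorithm uses $\Os(n^{5+2\eps})$ oracle calls and $\Os(n^{7+2\eps})$ other steps.
\end{claim}
\begin{proof}
The bound on the expected size in Lemma~\ref{lem:dict} holds for all weights and all input sets. By Markov's inequality, with the stated probability we have $|D_j|\le\Os(n^{1+\eps})$ for all $j$. Since $|Q_{j+1}|\le n|D_j|+\Os(|Q_j|)$, it follows that $|Q_j|\le\Os(n^{2+\eps})$ for all $j\le k$. The circuit uses $\Oh(n)$ gates for each tuple in $D_j$ and $\Os(1)$ gates for each tuple in $Q_j$. The remaining bounds follow from Lemma~\ref{lem:dict} with $N=\Os(n^{2+\eps})$.
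\end{proof}

It remains to provide the oracle. Let $H_i$ be the network with the same variables as $H$ and its first $i$ constraints. The polynomial $P_{H_0}^\A=\prod_l\sum_xw_l(x)$ has a circuit of size $\Oh(kn)$. For $i\ge1$, let $\alpha$ range over the at most $n^r$ assignments to the variables of the $i$th constraint, and let $R(\alpha)$ be the value of this constraint. Obtain $w^\alpha$ from $w$ by setting $w_l$ to zero outside $\{\alpha(z_l)\}$, for each of these variables $z_l$. Then
\[P_{H_i}^\A(w)=\sum_\alpha R(\alpha)\,P_{H_{i-1}}^\A(w^\alpha).\]
So a circuit of size $\Os(n^{2+\eps})$ for $H_{i-1}$ answers an oracle call for $H_i$ in $\Os(n^{r+2+\eps})$ steps. We run the algorithm for $H_1,\ldots,H_q$ in turn. By Claims~\ref{clm:generic} and~\ref{clm:cost}, all runs succeed with probability at least $4/5$. The total number of steps is then $\Os(n^{r+7+3\eps})\le\Os(n^{r+8})$.
\end{proof}

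\paragraph{Hardness}
The other half of the dichotomy is a direct application of grids. The following lemma is unconditional.

\begin{lemma}\label{lem:hard}
Let $\CC$ be a hereditary class that is not dependent. For every $k$ there are networks $H_1,\ldots,H_s$ such that for every $m$, some $\A\in\CC$ with $\Oh_\CC(m^2)$ elements satisfies
\[\Clique_{m,k}=P^\A_{H_1}(w^{(1)})+\cdots+P^\A_{H_s}(w^{(s)}),\]
where all weights are affine functions of the variables $E_{ij}$ and $X_i$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:grid}, some term $F$ has unbounded grid number on $\CC$. By part~(i) and heredity, it has an $m$-grid in a structure $\A\in\CC$ with $\Oh(m^2)$ elements. Apply part~(ii) to the matrix with entries $E_{ij}$ for $i<j$ and zeros elsewhere. The elements $a_i$ are distinct, so we can set $u(a_i)\coloneqq X_i$, and $u\coloneqq0$ on all other elements. Then
\[\sum_{z_1,\ldots,z_k\in V}\ \prod_{l<l'}B_F(z_l,z_{l'})\prod_lu(z_l)=\Clique_{m,k}.\]
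Expanding the product turns the left side into a sum of networks that depend only on $F$ and $k$. The different copies of $B_F$ share only the variables $z_l$, so all weights remain affine.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dichotomy}]
By Theorem~\ref{thm:algo}, (1) implies (2) and (4), and clearly (4) implies (3). If (3) holds and (1) fails, then Lemma~\ref{lem:hard} gives circuits of size $\Oh_k(m^{2c}+m^4)$ for $\Clique_{m,k}$, contrary to the assumption.

It remains to derive (3) from (2). Fix $\A$ and $H$. Within its time bound, the algorithm has finitely many computation paths, determined by its random choices and by the outcomes of its zero tests. Each path taken by some input is a circuit with divisions, and computes a rational function of $w$. For every $w\in\F^{kn}$, one of these functions agrees with $P_H^\A$ at $w$. As $\F$ is infinite, $\F^{kn}$ is not a finite union of hypersurfaces. Hence one of the functions equals $P_H^\A$, and Lemma~\ref{lem:strassen} completes the proof.
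\end{proof}

\appendix

\section{Short Subdivisions}

The proof combines ball growing with dependent random choice~\cite{drc}. We use twice that in a graph with $N$ vertices and $e$ edges, the minimum-degree greedy algorithm finds an independent set of size at least $N^2/(N+2e)$.

\begin{proof}[Proof of Lemma~\ref{lem:subdiv}]
Put $\eta\coloneqq\delta/20$, $\kappa\coloneqq\lceil t^\eta\rceil$, $h\coloneqq\lceil1/\eta\rceil$, and $\ell\coloneqq\lceil4h/\delta\rceil$. We take $t_0$ large enough for the estimates below. We maintain a subgraph $G$ and a lower bound $d$ on its minimum degree, starting with the input graph and $d=t^\delta$.

\smallskip\noindent\emph{Shrinking.}
Suppose we find a set $Z$ with $|Z|\le d/2$ and a ball of radius $\ell$ in $G-Z$ with at most $|V(G)|/\kappa$ vertices. Let $B_0\subseteq\cdots\subseteq B_\ell$ be the balls in $G-Z$ with the same center. Some $i<\ell$ satisfies $|B_{i+1}|\le t^{1/\ell}|B_i|$. As $G-Z$ has minimum degree at least $d/2$, the set $B_{i+1}$ induces at least $d|B_i|/4$ edges. It therefore contains a subgraph of minimum degree at least $d/(4t^{1/\ell})$. We replace $G$ by this subgraph and $d$ by this number.

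During the first $h$ such steps we have $d\ge4^{-h}t^{3\delta/4}\ge t^{\delta/2}$. After $h$ steps, at most $t/\kappa^h\le1$ vertices would remain, which is impossible. So we shrink fewer than $h$ times, and $d\ge t^{\delta/2}$ throughout.

\smallskip\noindent\emph{Linking.}
Choose a set $U$ of $\kappa^3$ vertices of $G$. Go through the pairs in $U$. Whenever possible, join the pair by a path of length at most $2\ell$ whose interior avoids $U$ and all earlier paths. Let $\Gamma$ be the graph on $U$ formed by the joined pairs, and let $Z_0$ be the union of $U$ and all the paths. Then $|Z_0|\le\kappa^3+\ell\kappa^6\le d/2$.

Suppose the greedy algorithm finds an independent set $I$ of size $\kappa$ in $\Gamma$, and put $Z\coloneqq Z_0\setminus I$. The vertices of $I$ have pairwise distance more than $2\ell$ in $G-Z$. Otherwise, a shortest path between a closest pair would have its interior outside $Z_0$, and that pair would have been joined. So the $\kappa$ balls of radius $\ell$ around these vertices are disjoint. We shrink using the smallest ball, and start linking anew.

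\smallskip\noindent\emph{Finding the clique.}
Eventually the greedy algorithm finds no such set, so $\Gamma$ has average degree at least $\kappa^2-1\ge\kappa^2/2$. Let $M\coloneqq\lfloor\kappa^{1/3}/2\rfloor$. Call a pair in $U$ \emph{poor} if it has fewer than $M^2$ common neighbors in $\Gamma$. For $z\in U$, let $n_z$ be its degree and $e_z$ the number of poor pairs in its neighborhood. Then
\[\sum_zn_z^2\ge\kappa^7/4\qquad\text{and}\qquad\sum_z(n_z+2e_z)\le\kappa^6+M^2\kappa^6\le2M^2\kappa^6 .\]
Hence some $z$ satisfies $n_z^2/(n_z+2e_z)\ge\kappa/(8M^2)\ge M$. In its neighborhood, the greedy algorithm finds $M$ vertices that contain no poor pair. Since $M^2\ge M+\binom M2$, we can choose for each pair of them a private common neighbor outside these $M$ vertices. Replacing the edges of $\Gamma$ by their paths gives a subdivision of $K_M$ with paths of length at most $\rho\coloneqq4\ell$. We have $M\ge t^\gamma$ for $\gamma\coloneqq\eta/4$.

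The running time is dominated by $\Oh(h\kappa^6)$ breadth-first searches, and is $\Oh_\delta(t^3)$.
\end{proof}

\section{Examples}

In this appendix we prove Proposition~\ref{prop:examples}.

\subsection{Perturbations of low rank}

The \emph{support graph} of a matrix $S$ joins distinct $x,y$ if $S(x,y)\ne0$ or $S(y,x)\ne0$. The following definition is modeled on flip-breakability~\cite{flip}. A class $\CC$ of matrices is \emph{breakable} if for every $\rho$ there is $d$, and for every $m$ there is $N$, such that the following holds. For every $A\in\CC$ and every set $W$ of $N$ indices, there are sets $W_1,W_2\subseteq W$ of size $m$ and a matrix $L$ of rank at most $d$ such that $W_1$ and $W_2$ are at distance more than $\rho$ in the support graph of $A-L$. Here $d$ does not depend on $m$.

\begin{lemma}\label{lem:break}
Every breakable class is dependent.
\end{lemma}
\begin{proof}
Suppose not. By Lemma~\ref{lem:grid}, there is a term $B(a,a')$ that realizes every square matrix on a set of the form $W\times W$ in some $A\in\CC$. Let $\rho$ bound the number of variables in its networks, and let $d$ be given by breakability.

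Suppose $A=S+L$, where $L(x,y)=\sum_{i=1}^df_i(x)g_i(y)$. Substitute this into $B$, expand, and absorb the functions $f_i,g_i$ into the weights. This writes $B$ as a sum of at most $c$ networks over $S$, where $c$ depends only on $B$ and $d$. If the constraints of such a network connect $a$ to $a'$, then it vanishes on pairs at distance more than $\rho$ in the support graph of $S$. If they do not, it has rank at most $1$. Therefore $B$ has rank at most $c$ on $W_1\times W_2$, for any two sets $W_1,W_2$ at distance more than $\rho$.

Take $m\coloneqq c+1$ and the corresponding $N$. Realize on $W\times W$ an $N\times N$ matrix all of whose minors are nonzero; it exists because $\F$ is infinite. For the sets $W_1,W_2$ given by breakability, the rank on $W_1\times W_2$ is $c+1$, a contradiction.
\end{proof}

The lemma applies to three of our examples.
\begin{itemize}
\item \emph{Monadically dependent graph classes} are flip-breakable~\cite[Theorem~1.3]{flip}. This is the condition above, with distances measured after partitioning the vertices into $d$ parts and complementing the adjacency between some pairs of parts. Let $L(x,y)$ be $1$ if the parts of $x$ and $y$ form such a pair, and $0$ otherwise. Then $L$ has rank at most $d$, and the support graph of $A-L$ is the flipped graph.
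\item \emph{Nowhere dense classes} are uniformly quasi-wide~\cite{sparsity}. That is, for every $\rho$ there is $d$ such that every sufficiently large set $W$ contains $2m$ vertices at pairwise distance more than $\rho$ after at most $d$ other vertices are deleted. Let $L$ agree with $A$ in the rows and columns of the deleted vertices and be zero elsewhere. Its rank is at most $2d$.
\item For a \emph{$d$-quasiseparable} matrix, cut the order at the median of $W$ and let $L$ consist of the two off-diagonal blocks. Then $L$ has rank at most $2d$, and $A-L$ is block diagonal.
\end{itemize}

\subsection{Cauchy-like matrices}

Let $K(x,y)\coloneqq1/(p_x-p_y)$ for $x\ne y$ and $K(x,x)\coloneqq0$, and let $[x=y]$ be the indicator of equality. Checking each pattern of equalities among $x,y,z$ verifies the partial fraction identity
\begin{equation}\label{eq:pf}
\begin{split}
K(x,y)K(x,z)={}&K(y,z)\big(K(x,y)-K(x,z)\big)+[y=z]\,K(x,y)^2\\
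&+\big([x=y]+[x=z]\big)K(y,z)^2 .
\end{split}
\end{equation}
A \emph{monomial} is a product of unary functions and of binary factors $K(y,z)$ and $[y=z]$ between distinct variables. The \emph{partners} of a variable are the variables with which it shares a binary factor.

\begin{claim}
For every variable $x$, a monomial is a sum of monomials in which $x$ has at most one partner. Their number and length are bounded in terms of the length of the given monomial.
\end{claim}
\begin{proof}
If there is a factor $[x=y]$, replace $x$ by $y$ in all other factors. Otherwise, if $x$ has two partners $y,z$, apply \eqref{eq:pf}, using that $K$ is antisymmetric. The first summand has fewer $K$-factors containing $x$. In the second, the factor $[y=z]$ lets us replace every remaining $K(x,z)$ by $K(x,y)$. This keeps the number of $K$-factors containing $x$ and removes a partner. The third summand falls under the first case. The claim follows by induction on the number of $K$-factors containing $x$, and then on the number of partners.
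\end{proof}

A $d$-Cauchy-like matrix is a sum of $d+1$ monomials, one of them for the diagonal. Let $F(x;a,b)$ be a term over it. Summing out a variable with at most one partner turns a monomial into a monomial. So we can use the claim to eliminate the bound variables of $F$ one by one, and then apply it once more to $x$. This writes $F$ as a sum of at most $c=c(F,d)$ functions, each of the form $\varphi(a,b)\psi(x,a)$ or $\varphi(a,b)\psi(x,b)$. The vectors of an $m$-grid therefore span a space of dimension at most $cm$. Hence $m\le c$, which completes the proof of part~(b).

\subsection{Classes with large grids}

Suppose a graph class is not monadically dependent. By the forbidden subgraph characterization in~\cite{flip}, it contains as induced subgraphs either arbitrarily large comparability grids, or, for a fixed $\ell\ge1$, arbitrarily large flipped star, clique, or half-graph $\ell$-crossings.

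The \emph{comparability grid} on $\{0,\ldots,m\}^2$ joins two points if they are comparable coordinatewise. Put $a_i\coloneqq(i,0)$, $b_j\coloneqq(0,j)$, and $x_{ij}\coloneqq(i,j)$ for $i,j\in[m]$. Then
\[A(x_{i'j'},a_i)\,A(x_{i'j'},b_j)=[i\le i']\,[j\le j'].\]
This $m^2\times m^2$ matrix is unitriangular, so we have an $m$-grid.

An \emph{$\ell$-crossing} of order $m$ has roots $a_i,b_j$ and disjoint $\ell$-vertex paths $\pi_{ij}$. Its layers are the set of all $a_i$, then the sets of $h$th vertices of the paths for $h=1,\ldots,\ell$, and then the set of all $b_j$. In star and clique crossings, $a_i$ is adjacent to the start of $\pi_{i'j'}$ exactly when $i=i'$, and $b_j$ is adjacent to its end exactly when $j=j'$. In half-graph crossings, the conditions are $i\le i'$ and $j\le j'$. All further edges lie within layers. A \emph{flipped} crossing is obtained by complementing the adjacency between or within some layers.

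Let $F(x;a,b)$ be the term given by a path from $a$ to $b$ with $\ell$ inner variables, the first of which is $x$. Weights restrict each variable to its layer. Consecutive variables are joined by $A$ or by $1-A$, whichever undoes the flip. There are finitely many such terms, so one of them works for arbitrarily large $m$. At the start of $\pi_{i'j'}$, the vector $F(\cdot\,;a_i,b_j)$ has the entry $[i=i'][j=j']$ or $[i\le i'][j\le j']$. Again we have an $m$-grid. This completes the proof of part~(a).

For part~(c) we use $F(x;a,b)=A(x,a)A(x,b)$. First let $A(x,y)=K(x,y)$ for $y<x$, and $A(x,y)=0$ otherwise. Choose indices and $m$-element sets $X_i$ in the order
\[b_1<\cdots<b_m<a_1<X_1<a_2<X_2<\cdots<a_m<X_m .\]
The vector $F(\cdot\,;a_i,b_j)$ vanishes on $X_{i'}$ for $i'<i$, so the matrix of these vectors on $X_1\cup\cdots\cup X_m$ is block triangular. Its $i$th diagonal block has the entries $K(x,a_i)K(x,b_j)$ for $x\in X_i$ and $j\in[m]$. This is a nonsingular Cauchy block, rescaled by the nonzero factors $K(x,a_i)$. Hence we have an $m$-grid.

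Finally, let $A$ be the Fourier matrix of order $m^2$, and put $a_i\coloneqq i-1$ and $b_j\coloneqq m(j-1)$. The vectors $F(\cdot\,;a_i,b_j)$ are the $m^2$ distinct characters of $\mathbb Z/m^2\mathbb Z$, so they are linearly independent. \qed

\end{document}
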